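\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\tX}{\widetilde X}
\newcommand{\tS}{\widetilde S}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathbf{IC}}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\lc}{\mathsf c}
\newcommand{\uA}{\mathsf A}
\newcommand{\uB}{\mathsf B}
\DeclareMathOperator{\Hom}{Hom}

\title{Schubert calculus and torsion in two-step flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We realise numbers from the Schubert calculus of Grassmannians as intersection forms on two-step flag varieties. It follows that every prime up to an exponential bound is a torsion prime for these varieties, and we show that the exponent is optimal up to a logarithmic factor. As applications, James's conjecture fails for every quantum characteristic $e\ge3$, and for every large prime $p$ it fails in the principal block of a symmetric group of degree $O(p\log p)$.
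\end{abstract}

\maketitle

\section{Introduction}

The conjectures of Lusztig and James predict that the simple modules of reductive groups and of symmetric groups are described by Kazhdan--Lusztig polynomials once the characteristic passes a modest bound. Whether a given prime behaves in this way is decided by certain integer matrices, the intersection forms of Soergel bimodules or, equivalently, of parity sheaves on flag varieties. The primes at which their ranks drop are called torsion primes.

He and Williamson \cite{HW} expressed some entries of these matrices in the nil Hecke ring. With this formula Williamson \cite{W1} refuted the expected bounds in both conjectures. In an appendix with Kontorovich and McNamara he proved that the largest torsion prime for $GL_n$ grows at least exponentially with $n$. A geometric proof appears in \cite{W2}, and the prevalence of torsion is studied in \cite{BT}. In the other direction, Fiebig \cite{Fie} gave an enormous upper bound.

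The examples of \cite{W2} lie in partial flag varieties whose number of steps grows with the rank. At the opposite extreme, Schubert varieties in Grassmannians have no torsion at all, by Zelevinsky's small resolutions \cite{Z}. It is natural to ask where between these extremes the explosion begins, and how large it is.

In this paper we show that it begins at two steps. Let $\Fl(d,2d;3d)$ be the variety of flags $A\subset B\subset\C^{3d}$ with $\dim A=d$ and $\dim B=2d$. We show that a family of numbers, which includes all Littlewood--Richardson coefficients, occurs among its intersection forms (Theorem \ref{thm:main}). We deduce that the least prime $g(d)$ which is \emph{not} a torsion prime for this variety satisfies
\[
\exp(cd)<g(d)\le\exp(Cd\log d)\qquad(d\ge2)
\]
for absolute constants $c,C>0$ (Theorem \ref{thm:growth}). Thus every prime in an exponential range occurs, and $g(d)=\exp(d^{1+o(1)})$. The same growth holds for all partial flag varieties of $GL_n$ with $n^{o(1)}$ steps and three blocks of size proportional to $n$. The lower bound also holds for isotropic Grassmannians.

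Two steps are few enough to give new information on decomposition numbers (Theorem \ref{thm:james}). First, James's conjecture fails for Hecke algebras of every quantum characteristic $e\ge3$, for all large $p$. The earlier counterexamples known to us are those of \cite{W1}, where $e$ is large, and one found by Speyer \cite{Sp} with $e=4$. Second, for every large prime $p$ the conjecture fails in the principal block of $S_{pw}$ with $w=O(\log p)$. The counterexamples of \cite{W1} occur for a sparser set of primes, with $w$ of order $(\log p)^2$.

Several ingredients come from earlier work. Computing an intersection form as the Euler number of a smooth fibre is the method of \cite{W2}, and the use of continued fractions goes back to the appendix of \cite{W1}. Our varieties are relatives of Zelevinsky's resolutions, and the determinant in Lemma \ref{lem:det} is of Kempf--Laksov type \cite{KL}. In characteristic zero, exponentially large $\mu$-coefficients were recently found in a three-block setting in \cite{GLTV}.

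We do not remove the factor $\log d$ above, and we do not determine the growth of torsion for full flag varieties. Our method says nothing about James's conjecture for $e=2$.

\section{Background}

\subsection{}
Let $G=GL_n(\C)$ and let $v_1,\dots,v_n$ be the standard basis of $\C^n$. Set $E_i=\langle v_1,\dots,v_i\rangle$. Let $\mathbf B$ be the stabiliser of this flag, $T$ the diagonal torus and $W=S_n$ the Weyl group.

An \emph{$r$-step flag variety} $\X=G/P$ parametrises flags $V^1\subset\dots\subset V^r$ of fixed dimensions in $\C^n$. Its \emph{blocks} are the dimensions of the $r+1$ successive quotients. For a $T$-fixed point $x\in\X$ we write $X_x=\mathbf Bx$ for the Schubert cell and $S_x$ for the opposite cell. The point $x$ has an open neighbourhood isomorphic to $X_x\times S_x$, which meets $\overline{X}_x$ in $X_x$.

\subsection{}
For a field $\Bbbk$, let $\E_x(\Bbbk)$ be the indecomposable parity sheaf with support $\overline X_x$ \cite{JMW}. We have $\E_x(\Q)=\IC_x(\Q)$. We call $p$ a \emph{torsion prime} for $\X$ if, for some $x$, the stalks of $\E_x(\F_p)$ and $\E_x(\Q)$ have different graded dimensions. In terms of Soergel bimodules, this says that the $p$-canonical and Kazhdan--Lusztig basis elements differ for some element which is longest in its coset modulo $W_P$. The former is always a non-negative combination of Kazhdan--Lusztig basis elements \cite[Proposition 4.2]{JW}.

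\subsection{}\label{forms}
Let $\tX$ be a smooth connected projective $\mathbf B$-variety with finitely many $T$-fixed points, and let $f:\tX\to\X$ be equivariant. Fix $x$ in the image of $f$ and put $F=f^{-1}(x)$ and $\tS=f^{-1}(S_x)$. Then $\tS$ is smooth of dimension $m=\dim\tX-\dim X_x$. The space $f^{-1}(X_x)\cong X_x\times F$ is a union of Bia{\l}ynicki-Birula cells, so $H_*(F;\Z)$ is free and concentrated in even degrees.

Intersection in $\tS$ defines the \emph{intersection forms}
\[
H_{m+j}(F;\Z)\times H_{m-j}(F;\Z)\to\Z .
\]
By \cite[\S3]{JMW}, the rank of the $j$th form over $\Bbbk$ is the multiplicity of $\E_x(\Bbbk)[j]$ in $f_*\Bbbk[\dim\tX]$. The stalks of this direct image have dimensions independent of $\Bbbk$. This has the following consequences.
\begin{enumerate}
\item If some intersection form has smaller rank over $\F_p$ than over $\Q$, then $p$ is a torsion prime.
\item If every Schubert variety in $\X$ has a resolution $f$ as above for which no rank drops modulo $p$, then $p$ is not a torsion prime.
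\end{enumerate}
Suppose that $F$ is smooth and connected of dimension $m/2$. Then the form with $j=0$ is the $1\times1$ matrix with entry $\int_Fe(N)$, where $N$ is the normal bundle of $F$ in $\tS$.

\subsection{}\label{levi}
The definition of torsion prime makes sense for any reductive group. Let $P'\supset\mathbf B$ be a parabolic subgroup with Levi factor $L$. A $P'$-orbit in $G/P$ is an affine bundle over a partial flag variety $L/Q$, compatibly with the Schubert cells, and it is open in its closure. Indecomposable parity sheaves remain indecomposable, or become zero, on restriction to an open union of strata \cite[Proposition 2.11]{JMW}. Pull-back along an affine bundle is fully faithful. Hence every torsion prime for $L/Q$ is a torsion prime for $G/P$.

In particular, a torsion prime for $\Fl(d,2d;3d)$ is a torsion prime for every partial flag variety having three blocks of size at least $d$.

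\subsection{}\label{gysin}
Fix $k\ge1$. The Schur polynomials $s_\lambda$, for $\lambda$ with at most $k$ parts, form a basis of the ring of symmetric polynomials in $k$ variables. Define a linear operator on this ring by
\[
D(s_\lambda)=\begin{cases}s_{(\lambda_1-1,\dots,\lambda_k-1)}&\text{if }\lambda_k>0,\\0&\text{otherwise.}\end{cases}
\]
It is a left inverse to multiplication by the product of the variables.

For a bundle $Q$ of rank $k$ and a symmetric polynomial $g$, we write $g(Q)$ for the value of $g$ on the Chern roots of $Q$. We use two standard Gysin formulas (see \cite[Chapter 4]{FP}).

First, let $\pi$ be the projection from the bundle of lines in $Q\oplus\C$, and let $Q'$ be the universal quotient. Then
\begin{equation}\label{eq:D}
\pi_*\,g(Q')=(Dg)(Q).
\end{equation}

Second, let $U_\bullet$ be the universal flag on the variety of complete flags in $\C^d$, and put $\xi_s=c_1((U_s/U_{s-1})^*)$. For polynomials $R_1,\dots,R_d$ in one variable,
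\begin{equation}\label{eq:flag}
\int\prod_sR_s(\xi_s)=\pm\det\bigl(\text{coefficient of }\xi^c\text{ in }R_s\bigr)_{1\le s\le d,\ 0\le c<d},
\end{equation}
where the sign depends only on $d$.

\section{Ladder varieties}

\subsection{}
Fix partitions $\mu_1,\dots,\mu_l$ with at most $k$ parts, and integers $r_1,\dots,r_l\ge0$ with $\sum|\mu_i|=k\sum r_i$. For degree reasons
\begin{equation}\label{eq:kappa}
\kappa=D^{r_1}\bigl(s_{\mu_1}\,D^{r_2}\bigl(s_{\mu_2}\cdots D^{r_l}(s_{\mu_l})\cdots\bigr)\bigr)
\end{equation}
is an integer. Let $j_i$ be the largest part of $\mu_i$, and put
\[
d=k+\sum_{i=1}^l(r_i+j_i+k).
\]
This section is devoted to the following result.

\begin{thm}\label{thm:main}
Suppose that $\kappa\ne0$. There are a map $f:\tX\to\Fl(d,2d;3d)$ as in \S\ref{forms} and a point $x$ such that the intersection form at $x$ in degree zero is the $1\times1$ matrix $(\pm\kappa)$. In particular, every prime dividing $\kappa$ is a torsion prime for $\Fl(d,2d;3d)$.
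\end{thm}

\subsection{}
We describe $\tX$ by a word in the letters $\la,\lb,\lc$ and $\uA^{(j)},\uB^{(j)}$. We omit the superscript when $j=1$. Let $n_t$ be the number of lower case letters among the first $t$ letters. The \emph{ladder variety} of the word consists of all sequences of subspaces
\[
A_t\subset B_t\subset E_{n_t},\qquad A_{t-1}\subset A_t,\qquad B_{t-1}\subset B_t,\qquad A_0=B_0=0,
\]
with the following dimensions. If letter $t$ is $\uA^{(j)}$, then $\dim A_t/A_{t-1}=j$. If it is $\uB^{(j)}$, then $\dim B_t/B_{t-1}=j$. Otherwise the subspace in question does not change.

Provided that the prescribed dimensions satisfy $\dim A_t\le\dim B_t\le n_t$, the ladder variety is a tower of Grassmannian bundles. The group $\mathbf B$ acts on it, and there are finitely many $T$-fixed points. The map $f$ sends a sequence to its last pair.

Our word has two parts. The first part is
\begin{equation}\label{eq:first}
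\la^k\cdot\prod_{i=1}^l\Bigl((\la\uB)^{r_i}\,(\la\uB\lc)^{j_i+k}\,\uA^{(j_i)}\Bigr)\cdot\uB^{(k)} .
\end{equation}
It contains $d$ letters $\la$ and at most $d$ letters $\lc$. Let $t_i$ be the position of the letter $\uA^{(j_i)}$, and let $f_i$ be the number of letters $\la$ which follow it. Writing $\mu'$ for the transpose of $\mu$, put
\[
J_i=\{\,f_i+k+u-1-(\mu_i')_u\;:\;1\le u\le j_i\,\}.
\]
This set has $j_i$ elements and lies in the interval $[f_i,\,f_i+j_i+k-2]$. With $f_0=d$ we have $f_{i-1}-f_i\ge j_i+k$, so
\begin{equation}\label{eq:J}
J_i\subset[f_i,f_{i-1}-1].
\end{equation}
Hence the $J_i$ are disjoint subsets of $\{0,\dots,d-1\}$. Let $J$ be their union.

The second part of the word is obtained as follows. For $c=0,1,\dots,d-1$ in turn, write $\lb\uB$ if $c\in J$, and write $\uA\lb\uB$ if $c\notin J$. Then append letters $\lc$ until there are $d$ of them in the whole word.

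The dimension inequalities hold at every step, and the last pair has dimensions $(d,2d)$ in $\C^{3d}$. We therefore obtain $f:\tX\to\Fl(d,2d;3d)$.

Give $v_i$ the type of the $i$th lower case letter. Let $A$ be spanned by the vectors of type $\la$, and let $B$ be spanned by those of types $\la$ and $\lb$. We take $x=(A,B)$ and $F=f^{-1}(x)$.

\begin{lem}\label{lem:fibre}
The fibre $F$ is a tower of Grassmannian bundles. Put $Q_t=(B\cap E_{n_t})/B_t$. In the Grothendieck group of vector bundles on $F$, the normal bundle of $F$ in $\tS$ is
\[
[N]=\sum_{t:\ \text{letter $t$ is }\lc}[Q_t^*]\;+\;\sum_{t:\ \text{letter $t$ is some }\uA^{(j)}}b_t\,[(A_t/A_{t-1})^*],
\]
where $b_t$ is the number of letters $\lb$ before position $t$.
\end{lem}

\begin{proof}
A sequence lies in $F$ exactly when $A_t\subset A$ and $B_t\subset B$ for all $t$.

In the first part of the word we have $B\cap E_{n_t}\subset A$. So $B_t$ is chosen inside the fixed space $B\cap E_{n_t}$, and $A_t$ is chosen inside $B_t$ with no further condition. The first part ends with $B_t=A$. In the second part, each $\uB$ forces $B_t=B\cap E_{n_t}$, and each $A_t$ is chosen freely inside $A$. This proves the first claim.

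We now compare the relative tangent bundles of the two towers. A letter $\uB^{(j)}$ contributes
\[
\Hom(B_t/B_{t-1},\,E_{n_t}/B_t)\ \text{ for }\tX,\qquad \Hom(B_t/B_{t-1},\,Q_t)\ \text{ for }F.
\]
The difference is one copy of $(B_t/B_{t-1})^*$ for each earlier letter $\lc$. A letter $\uA^{(j)}$ contributes
\[
\Hom(A_t/A_{t-1},\,B_t/A_t)\ \text{ for }\tX,\qquad\Hom(A_t/A_{t-1},\,(A\cap B_t)/A_t)\ \text{ for }F.
\]
The difference is $b_t$ copies of $(A_t/A_{t-1})^*$.

Collect the terms of the first kind according to the letter $\lc$. A letter $\lc$ in position $t$ then contributes $[(B/B_t)^*]$. This is $[Q_t^*]$ plus a trivial bundle whose rank is the number of later letters $\la$ and $\lb$.

The dimension of $X_x$ is the number of pairs in which a $\lc$ precedes an $\la$ or a $\lb$, plus the number of pairs in which a $\lb$ precedes an $\la$. There are no pairs of the second kind. So the trivial bundles just found have total rank $\dim X_x$. They are exactly what is removed on passing from $\tX$ to $\tS$.
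\end{proof}

\subsection{}
Let $Y$ be the tower formed by the subspaces $B_t$ alone, and let $\varpi:F\to Y$ forget the $A_t$. The bundles $Q_t$ are defined on $Y$. The bundle $Q_t$ has rank $k$ when $t=t_i$, and also when letter $t$ is a $\lc$ of the first part. It is zero for the final letters $\lc$.

Let $\eta\in H^*(F)$ be the Euler class of the second sum in Lemma \ref{lem:fibre}. The purpose of the second part of the word is to convert $\eta$ into Schur classes at prescribed positions.

\begin{lem}\label{lem:det}
We have $\varpi_*\eta=\pm\prod_{i=1}^ls_{\mu_i}(Q_{t_i})$.
\end{lem}

\begin{proof}
Let $F'\to F$ be the bundle of complete flags $U_1\subset\dots\subset U_d=A$ which refine $(A_t)$. Each line $U_s/U_{s-1}$ belongs either to one of the letters $\uA^{(j_i)}$ or to a letter $\uA$ of the second part.

Inside the product of $Y$ with the variety of complete flags in $A$, the variety $F'$ is defined by the conditions $U_s\subset B_{t_i}$, for the lines belonging to $\uA^{(j_i)}$. Impose these conditions in increasing order of $s$. Each of them cuts out a projective subbundle, so it is the transverse vanishing of a section of $\Hom(U_s/U_{s-1},A/B_{t_i})$. The bundle $A/B_{t_i}$ is an extension of a trivial bundle of rank $f_i$ by $Q_{t_i}$. The Euler class of this Hom bundle is therefore $\xi_s^{f_i}\chi_i(\xi_s)$, where
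\[
\chi_i(\xi)=\xi^k+c_1(Q_{t_i})\xi^{k-1}+\dots+c_k(Q_{t_i}).
\]

To pass from $F$ to $F'$, multiply by the powers $\xi_s^0,\xi_s^1,\dots,\xi_s^{j_i-1}$ on the $j_i$ lines belonging to $\uA^{(j_i)}$. By \eqref{eq:flag}, the product of these powers integrates to $\pm1$ on the fibres of $F'\to F$. The class $\eta$ is the product of the classes $\xi_s^c$, one for each $c\notin J$, taken on the corresponding line of the second part.

By \eqref{eq:flag} again, $\pm\varpi_*\eta$ is the determinant of the coefficient matrix of the $d$ polynomials
\[
\xi^{f_i+v-1}\chi_i(\xi)\quad(1\le i\le l,\ 1\le v\le j_i),\qquad\qquad\xi^c\quad(0\le c<d,\ c\notin J).
\]
Expanding along the rows $\xi^c$ leaves the columns indexed by $J$. The rows with index $i$ are divisible by $\xi^{f_i}$, so by \eqref{eq:J} they vanish in the columns $J_{i'}$ for $i'>i$. The remaining matrix is thus block triangular. Its $i$th diagonal block has the entries
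\[
c_{(\mu_i')_u-u+v}(Q_{t_i}),\qquad1\le u,v\le j_i.
\]
By the dual Jacobi--Trudi identity, the determinant of this block is $s_{\mu_i}(Q_{t_i})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:fibre} and \ref{lem:det},
\[
\int_Fe(N)=\pm\int_Y\ \prod_tc_k(Q_t)\ \prod_{i=1}^ls_{\mu_i}(Q_{t_i}),
\]
where $t$ runs over the positions of the letters $\lc$ in \eqref{eq:first}.

We integrate over the tower $Y$, reading \eqref{eq:first} from right to left. The last letter $\uB^{(k)}$ involves no choice. At each subsequent stage, the part of the integrand which has been processed is $g(Q_t)$ for a symmetric polynomial $g$, and initially $g=1$. The letters act on $g$ as follows.
\begin{itemize}
\item The letter $\uA^{(j_i)}$ multiplies $g$ by $s_{\mu_i}$.
\item A letter $\lc$ multiplies $g$ by the product of the variables.
\item A pair $\la\uB$ is the choice of a line in $Q\oplus\C$, where $Q$ is the preceding quotient. By \eqref{eq:D} it replaces $g$ by $Dg$.
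\end{itemize}
Consequently each triple $\la\uB\lc$ acts as the identity. On reaching the initial segment $\la^k$ we have $g=\kappa$, and the remaining base is a point. Hence $\int_Fe(N)=\pm\kappa$.

Since $\kappa\ne0$, the rank of $N$ equals $\dim F$. The theorem now follows from \S\ref{forms}.
\end{proof}

\section{Growth of torsion}

\subsection{}
We now bound torsion primes from both sides.

\begin{thm}\label{thm:growth}
There are absolute constants $c,C>0$ with the following properties.
\begin{enumerate}
\item Every prime $p\le\exp(cd)$ is a torsion prime for every partial flag variety which has three blocks of size at least $d$.
\item For an $r$-step flag variety of $GL_n$, the product of all torsion primes is at most $\exp(n^{Crn})$, and some prime $p\le n^{Crn}$ is not a torsion prime.
\end{enumerate}
\end{thm}

For the lower bound we take $k=2$. The symmetric polynomials of degree two have the basis $s_{(1,1)},s_{(2)}$. Consider the operators
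\[
M_1(g)=D\bigl(s_{(2)}\,g\bigr),\qquad M_2(g)=D^2\bigl(s_{(3)}s_{(1)}\,g\bigr)
\]
on this lattice. Pieri's rule gives
\[
M_1=\begin{pmatrix}0&1\\1&1\end{pmatrix},\qquad M_2=\begin{pmatrix}0&1\\1&2\end{pmatrix}.
\]
Moreover $D s_{(1,1)}=1$ and $Ds_{(2)}=0$. So the top left entry of a product $M$ of $m$ such matrices is $DM(s_{(1,1)})$. This is a number of the form \eqref{eq:kappa} with $d\le10m+6$.

\begin{lem}\label{lem:selberg}
For every prime $p$ there is a product of $O(\log p)$ matrices $M_1$ and $M_2$ whose top left entry is a positive multiple of $p$.
\end{lem}

\begin{proof}
The set $\Sigma=\{M_1^2,\,M_1M_2,\,M_2M_1\}$ equals $M_1^2\cdot\{1,R,R'\}$, where
\[
R=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad R'=\begin{pmatrix}0&-1\\1&2\end{pmatrix}.
\]
The matrices $R$ and $R'$ generate $SL_2(\Z)$. By Selberg's theorem, the Cayley graphs of the groups $\Gamma=SL_2(\F_p)$ with respect to a fixed generating set of $SL_2(\Z)$ form an expander family \cite[\S4.4]{Lu}. Thus there is an $\varepsilon>0$, independent of $p$, such that
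\[
|\Sigma S|=|S\cup RS\cup R'S|\ge(1+\varepsilon)|S|\qquad\text{whenever }S\subset\Gamma\text{ and }|S|\le|\Gamma|/2.
\]
Inverses of the generators are not needed here, because $|gS\setminus S|=|g^{-1}S\setminus S|$.

It follows that $\Sigma^m$ covers more than half of $\Gamma$ for some $m=O(\log p)$, and then $\Sigma^{2m}$ covers $\Gamma$. Choose a product whose image in $\Gamma$ has top left entry zero. Its entries as an integer matrix are positive, since this is true of the elements of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(1)]
By Lemma \ref{lem:selberg} and Theorem \ref{thm:main}, each prime $p$ is a torsion prime for $\Fl(d',2d';3d')$ for some $d'=O(\log p)$. Now apply \S\ref{levi}.
\end{proof}

\subsection{}
The upper bound rests on the fact that a Schubert variety with few steps has a resolution by a short tower. As in \cite{Fie}, we then estimate the size of the relevant minors.

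\begin{proof}[Proof of Theorem \ref{thm:growth}(2)]
Let $y=(y^1\subset\dots\subset y^r)$ be a fixed point. Let $\tX$ be the variety of arrays $(V^i_h)$, for $1\le i\le r$ and $0\le h\le n$, such that
\[
\dim V^i_h=\dim(y^i\cap E_h),\qquad V^i_{h-1}\subset V^i_h\subset V^{i+1}_h,\qquad\text{where }V^{r+1}_h=E_h.
\]
Choose the subspaces in order of increasing $h$ and, for fixed $h$, of decreasing $i$. This exhibits $\tX$ as a tower of at most $rn$ projectivisations of bundles of rank at most $n$. The map $f$ which takes an array to $(V^i_n)_i$ is an isomorphism over $X_y$, so it is a resolution of $\overline X_y$.

Put $K=n^{rn}$. Then $K$ bounds the rank of $H^*(\tX)$, the number of fixed points in $\tX$ and the number of cells in $\X$. Also $\dim\tX\le n^2\le K$.

Let $\C^*$ act on the standard basis with weights $1,\dots,n$, ordered so that the attracting cells in $\X$ are the Schubert cells. For $j\le n^2$, the lattice $H^{2j}_{\C^*}(\tX;\Z)$ has a basis of at most $K$ monomials in the equivariant parameter and the Chern classes of the tautological lines. The restriction of such a monomial to a fixed point is an integer of absolute value at most $n^{n^2}$, times a power of the parameter.

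Fix $x\in\overline X_y$ and put $Z=f^{-1}(\overline X_x)$. Both $Z$ and its complement are paved by attracting cells. This has two consequences.
\begin{itemize}
\item The equivariant classes supported on $Z$ are those which vanish at every fixed point outside $Z$.
\item These classes surject onto $H_*(F;\Z)$, by restriction to $\tS$. Indeed, the Borel--Moore homology of $Z$ surjects onto that of its open part $X_x\times F$.
\end{itemize}
In each degree, the classes supported on $Z$ therefore form the integer kernel of a matrix with at most $K$ rows and columns and with entries bounded by $n^{n^2}$. By Cramer's rule this kernel has a basis whose coordinates are bounded by $\exp(K^{O(1)})$.

For two such classes $\alpha$ and $\beta$ of complementary degrees in $\tS$, localisation gives their intersection number as
\[
\sum_{q\in F^{T}}\frac{\alpha|_q\;\beta|_q}{e(T_q\tS)} .
\]
The denominators are non-zero integers, times a power of the parameter. So every intersection form at $x$ is represented, on generating sets, by a matrix of size at most $K$ with entries bounded by $\exp(K^{O(1)})$.

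Choose a non-zero minor of maximal size in each of these matrices, for all $x$, $y$ and all degrees. There are $K^{O(1)}$ such minors, so their product is at most $\exp(K^{O(1)})$ in absolute value. By \S\ref{forms}(2), every torsion prime divides this product. This proves the first claim. The second follows, after enlarging $C$, from Chebyshev's estimate that the product of the primes up to $t$ grows exponentially with $t$.
\end{proof}

\begin{remark}
Consider the Grassmannian of isotropic $h$-planes for a symplectic or orthogonal group of rank $m$, where $h\ge2d$ and $m-h\ge d$. Take a fixed point which contains $d$ of the first $3d$ basis vectors and the duals of $d$ others among them. Its orbit under the Levi subgroup $GL_{3d}$ is $\Fl(d,2d;3d)$. By \S\ref{levi}, every prime up to $\exp(cd)$ is a torsion prime for this Grassmannian. So outside type $A$, torsion already explodes for maximal parabolic subgroups.
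\end{remark}

\section{Decomposition numbers}

\subsection{}
Let $\mathcal H_N$ be the Hecke algebra of $S_N$ over a field of characteristic $p\ge0$, at a parameter of quantum characteristic $e$. For $e=p$ this is the group algebra of $S_N$. Write $d^{e,p}_{\lambda\mu}=[S^\lambda:D^\mu]$ for its decomposition numbers, where $\mu$ is $e$-regular. James \cite{Ja} conjectured that $d^{e,p}_{\lambda\mu}=d^{e,0}_{\lambda\mu}$ whenever $ep>N$.

\begin{thm}\label{thm:james}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item Let $e\ge3$, and let $p$ be a prime with $p\nmid e$ or $p=e$. There are partitions $\lambda,\mu$ of some $N\le Ce(\log p)^2$ with $d^{e,p}_{\lambda\mu}\ne d^{e,0}_{\lambda\mu}$. Hence, for every $e\ge3$, James's conjecture fails for all large $p$.
\item For every large prime $p$ there are $w\le C\log p$ and partitions $\lambda,\mu$ in the principal block of $S_{pw}$ with $d^{p,p}_{\lambda\mu}\ne d^{p,0}_{\lambda\mu}$. The two decomposition matrices then differ for every $S_N$ with $N\ge(w+2)p$.
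\end{enumerate}
\end{thm}

For elements $x,y$ of a finite or affine Weyl group of type $A$, let $h^p(x,y)$ be the total dimension of the stalk at $x$ of the parity sheaf $\E_y$ on the full flag variety, in characteristic $p\ge0$. For a standard parabolic subgroup $W'$, and for $x,y$ shortest in the cosets $W'x$ and $W'y$, put
\[
n^p_{W'}(x,y)=\sum_{u\in W'}(-1)^{\ell(u)}h^p(ux,y).
\]
Part (2) of the theorem requires a dual form of torsion.

\begin{lem}\label{lem:dual}
If $p$ is a torsion prime for $G/P$, then $n^p_{W_P}(x,y)\ne n^0_{W_P}(x,y)$ for some $x,y\in W$.
\end{lem}

\begin{proof}
Achar and Riche \cite[\S2]{AR} proved that the standard and simple perverse sheaves on $G/\mathbf B$ in characteristic $p$ satisfy
\[
[\Delta_x:\IC_y]=h^p(w_0x,w_0y).
\]
Suppose that $x$ is longest in $xW_P$. The shifted pull-back of the standard sheaf on $G/P$ indexed by $x$ has class $\sum_{u\in W_P}(-1)^{\ell(u)}[\Delta_{xu}]$, and simple sheaves pull back to simple sheaves. The numbers $h^p$ are unchanged on inverting both arguments. So the numbers $n^p_{W_P}$ are, after relabelling, the composition multiplicities of the standard perverse sheaves on $G/P$.

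Suppose that these multiplicities are the same as in characteristic zero. Then the sheaves $\IC_x(\F_p)$ and $\IC_x(\Q)$ on $G/P$ have the same expansions in standard classes.

Choose $y$ minimal such that $\E_y(\F_p)$ and $\IC_y(\Q)$ have different stalks. For $x<y$ we then have $\E_x(\F_p)=\IC_x(\F_p)$. Take a simple reflection $s$ with $sy<y$. The sheaf $\E_y(\F_p)$ is a summand of the convolution $\E_s*\E_{sy}$. This convolution has the same stalks as its counterpart over $\Q$, which is perverse. Hence $\E_y(\F_p)$ is perverse and has the stalks of
\[
\IC_y(\Q)\oplus\bigoplus_{x<y}\IC_x(\Q)^{\oplus a_x}
\]
for integers $a_x\ge0$ which are not all zero. By our supposition, $[\E_y(\F_p):\IC_x(\F_p)]=a_x$.

The dimension of a Hom space between parity complexes is determined by their stalks and costalks \cite[Proposition 2.6]{JMW}. So the spaces of maps $\IC_x\to\E_y$ and $\E_y\to\IC_x$ over $\F_p$ both have dimension $a_x$. Every composite $\IC_x\to\E_y\to\IC_x$ vanishes, because $\E_y$ is indecomposable. Thus $[\E_y(\F_p):\IC_x(\F_p)]\ge2a_x$ for all $x<y$, which is a contradiction.
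\end{proof}

\subsection{}
We recall the link with decomposition numbers. Let $\rho=(n-1,\dots,1,0)$, and let the affine Weyl group $W_{\rm aff}\supset W$ act on $\Z^n$ at level $e$. Let $\omega\in\Z^n$ lie in the closed fundamental alcove. Let $x,y\in W_{\rm aff}$ be shortest in $Wx$ and $Wy$, and longest in their cosets modulo the stabiliser of $\omega$. Suppose that $\lambda+\rho=x\omega$ and $\mu+\rho=y\omega$ for partitions $\lambda,\mu$ with at most $n$ parts, where $\mu$ is $e$-regular. Then
\begin{equation}\label{eq:tilt}
d^{e,p}_{\lambda\mu}=(T(\mu):\nabla(\lambda))=n^p_W(x,y).
\end{equation}
Here $T(\mu)$ is the tilting module for quantum $GL_n$. The first equality is due to Donkin \cite[Chapter 4]{Do}. The second is the character formula for tilting modules, proved in \cite{RW} for $e=p>n$, in \cite{EL} for general $e$ and $p$, and in \cite{So} for $p=0$.

Let $\nu$ be a dominant weight whose coordinate sum is divisible by $n$. Modulo $(1,\dots,1)$ it lies in the root lattice. Let $z$ be the shortest element in the double coset $Wt_\nu W$ of the corresponding translation. Then $zW=t_\nu W$, and $W'=W\cap z^{-1}Wz$ is a standard parabolic subgroup conjugate to the stabiliser of $\nu$. For $x,y\in W$ which are shortest in $W'x$ and $W'y$, we claim that
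\begin{equation}\label{eq:local}
n^p_W(zx,zy)=n^p_{W'}(x,y).
\end{equation}
Indeed, if $u\in W$ and $uzx\le zy$, then $uz\in zW$ by the minimality of $z$. Furthermore $h^p(zx',zy)=h^p(x',y)$ for $x'\in W$, by \cite[\S3]{Je}. This proves \eqref{eq:local}.

\begin{proof}[Proof of Theorem \ref{thm:james}]
By Theorem \ref{thm:growth}, $p$ is a torsion prime for $\Fl(d,2d;3d)$ for some $d=O(\log p)$. Put $n=3d$.

(1) Take $\nu=2\rho$, so that $W'$ is trivial. Take $\omega$ to be $(2^d,1^d,0^d)$, up to a multiple of $(1,\dots,1)$. Since $e\ge3$, its stabiliser is $W_P=S_d\times S_d\times S_d$. There are $x,y\in W$, longest in their cosets modulo $W_P$, with $h^p(x,y)\ne h^0(x,y)$. By \eqref{eq:tilt} and \eqref{eq:local} we obtain $d^{e,p}_{\lambda\mu}\ne d^{e,0}_{\lambda\mu}$, where $\lambda+\rho$ and $\mu+\rho$ have the form
\[
2e\rho+(\text{a rearrangement of }(2^d,1^d,0^d)).
\]
These partitions have distinct parts, so they are $e$-regular. Their size is $(2e-1)\binom n2+n\le en^2$.

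(2) Let $e=p$, and let $p$ be large enough that $n+1<p$. Take $\nu=(2^d,1^d,0^d)$, so that $W'=S_d\times S_d\times S_d$. Take $\omega$ to be $\rho$, up to a multiple of $(1,\dots,1)$. Its stabiliser is trivial. By Lemma \ref{lem:dual}, \eqref{eq:tilt} and \eqref{eq:local} we obtain $d^{p,p}_{\lambda\mu}\ne d^{p,0}_{\lambda\mu}$, where $\lambda+\rho$ and $\mu+\rho$ have the form
\[
p\nu+(\text{a rearrangement of }\rho).
\]
These partitions have fewer than $p$ parts, so they are $p$-regular. They have empty $p$-core and size $pn$, so we may take $w=n$.

Finally, $\lambda_1,\mu_1\le2p$. For $N\ge(w+2)p$ we may therefore add to both partitions a new first row of length $N-pw$, and they remain $p$-regular. This changes neither decomposition number, by the compatibility of tilting modules with Levi subgroups \cite[Chapter 4]{Do}.
\end{proof}

\section{Examples}

\subsection{}
Let $\alpha,\beta,\gamma$ be partitions in a $k\times r$ rectangle with $|\alpha|+|\beta|+|\gamma|=kr$. Then $D^r(s_\alpha s_\beta s_\gamma)$ is the coefficient of $s_{(r^k)}$ in the product. This is the triple intersection number of the corresponding Schubert classes in the Grassmannian of $k$-planes in $\C^{k+r}$. It has the form \eqref{eq:kappa} with $d\le4(k+r)$. So every non-zero structure constant of a Grassmannian in $\C^m$ is, up to sign, an intersection form on a two-step flag variety in dimension at most $12m$.

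\subsection{}
The number $DM_1^m(s_{(2)})$ is the top right entry of $M_1^m$, which is the Fibonacci number $F_m$. It has the form \eqref{eq:kappa} with $k=2$ and $d=5m+7$.

\subsubsection{}
The number $F_{13}=233$ is prime, so it is a torsion prime for $\Fl(72,144;216)$. Here $n=216<233$. The proof of Theorem \ref{thm:james}(2) gives a counterexample to James's conjecture in the principal block of $S_{50328}$ in characteristic $233$. For comparison, the smallest symmetric group reached by the examples of \cite{W1} has degree $1744860$ (see \cite{Sp}).

\subsubsection{}
The number $F_{29}=514229$ is prime, so it is a torsion prime for $\Fl(152,304;456)$. Here $n^2=207936<514229$. The proof of Theorem \ref{thm:james}(1) shows that James's conjecture fails in this one characteristic for every $e\ge3$ which occurs there, and in particular for $e=3$.

\end{document}
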